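\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{ques}{Question}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ree}{Re}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Lu's inequality in every representation]{Lu's inequality in every representation and the Bochner technique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

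\begin{abstract}
The conjecture of Lu and Wenzel is a majorization statement for the spectrum of $Y\mapsto[X^*,[X,Y]]$. For normal $X$ it is Lu's inequality, which implies the DDVV inequality. We show that Lu's inequality is the adjoint case of a theorem valid in every irreducible representation of every compact Lie group. For a unit vector $v$ and an orthonormal basis $X_a$ of the Lie algebra, the numbers $\|X_av\|^2$ are majorized by $|\Lambda|^2$ and the numbers $(\Lambda,\alpha)$, where $\Lambda$ is the highest weight and $\alpha$ runs over the positive roots. This gives a new lower bound for all Weitzenb\"ock curvature terms and strengthens the vanishing theorems of Petersen and Wink. For instance, let $\mu_1\leq\mu_2\leq\cdots$ be the eigenvalues of the curvature operator. A closed manifold of dimension $n\geq8$ with $2\mu_1+\mu_2+\cdots+\mu_{n-1}>0$ has $b_1=\cdots=b_{n-1}=0$. A closed K\"ahler manifold of complex dimension $m$ whose K\"ahler curvature operator satisfies $m\mu_1+2(\mu_2+\cdots+\mu_m)>0$ has the real cohomology ring of $\mathbb{CP}^m$.
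\end{abstract}

\maketitle

\section{Introduction}\label{sect-intr}
B\"ottcher and Wenzel \cite{BW05} conjectured in 2005 that
$$\|[X,Y]\|^2\leq2\|X\|^2\|Y\|^2$$
for the Frobenius norm of square matrices. This BW inequality was proved in \cite{VJ08,Lu11} for real matrices and in \cite{BW08} for complex ones. Submanifold geometry supplies a second commutator estimate, the DDVV inequality
$$\sum_{i,j}\|[B_i,B_j]\|^2\leq\Big(\sum_i\|B_i\|^2\Big)^2$$
for real symmetric matrices, which is due to Lu \cite{Lu11} and to Ge and Tang \cite{GT08}. Lu's proof rests on a bound for the sums of the largest eigenvalues of
$$T_X(Y)=[X^*,[X,Y]]$$
when $X$ is symmetric. Lu and Wenzel \cite{LW17} proposed an extension to arbitrary $X$, to which Ge, Li, Lu and Zhou \cite{GLLZ} gave the following form.

\begin{conj}[LW Conjecture]\label{conj-LW}
If $X\in M(n,\mathbb{C})$ and $\|X\|=1$, then the eigenvalues of $T_X$ are weakly majorized by the multiset $\{2^2,1^{2n-4},0^{(n-1)^2+1}\}$, where exponents denote multiplicities.
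\end{conj}

They verified it for normal $X$, for $X$ of rank one and for $n\leq3$. We refer to the normal case as \emph{Lu's inequality}. Recently Fox \cite{Fox} proved the BW inequality in every complex simple Lie algebra, and asked whether the bounds of Lu and Wenzel are governed by root data.

In this paper we replace the adjoint representation by an arbitrary one. Let $K$ be a compact connected Lie group, and give its Lie algebra $\kk$ an invariant inner product. Put $\g=\kk\otimes\mathbb{C}$ and $N=\dim\kk$. Let $V$ be an irreducible unitary representation with highest weight $\Lambda$. For $v\in V$ define a Hermitian operator $T_v$ on $\g$ by
$$\ip{T_vy}{y}=\|yv\|^2,\qquad y\in\g.$$
The restriction of this form to $\kk$ defines a real symmetric operator $S_v$ on $\kk$. In an orthonormal basis of $\kk$, the matrix of $S_v$ is the real part of the matrix of $T_v$. Let
$$\omega(\Lambda)=(\omega_1\geq\omega_2\geq\cdots\geq\omega_N)$$
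consist of the numbers
\begin{equation}\label{omega}
|\Lambda|^2\qquad\text{and}\qquad(\Lambda,\alpha),\quad\alpha\text{ a positive root},
\end{equation}
completed by zeros. This is the spectrum of $T_z$ for a unit highest weight vector $z$. Our main result is the following.

\begin{thm}\label{thm-main}
For every unit vector $v\in V$, the eigenvalues of $S_v$ are majorized by $\omega(\Lambda)$. That is, for all orthonormal $X_1,\cdots,X_k\in\kk$,
\begin{equation}\label{ineq-main}
\sum_{a=1}^k\|X_av\|^2\leq\omega_1+\cdots+\omega_k,
\end{equation}
with equality when $k=N$.
\end{thm}

For $V=\g=\mathfrak{sl}(n,\mathbb{C})$ and $v=X$, the operator $T_v$ is $T_X$ and the nonzero entries of $\omega(\Lambda)$ are $\{2^2,1^{2n-4}\}$. If $X$ is normal, then $T_X$ is real in an orthonormal basis of $\kk$, so Theorem \ref{thm-main} is Lu's inequality. The bound \eqref{ineq-main} is attained for every $k$ by spherical harmonics. It is also asymptotically sharp, up to and including the second order term, along the multiples of any highest weight (Section \ref{sect-sharp}).

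For complex elements of the Lie algebra we lose a universal factor on the numbers $(\Lambda,\alpha)$, and nothing on $|\Lambda|^2$.

\begin{thm}\label{thm-complex}
For every unit vector $v\in V$, the eigenvalues of $T_v$ are weakly majorized by the numbers $|\Lambda|^2$ and $\frac54(\Lambda,\alpha)$, $\alpha>0$, completed by zeros. In particular, if $|\Lambda|^2\geq\frac54(\Lambda,\alpha)$ for all roots $\alpha$, then the sharp BW-type inequality
\begin{equation}\label{ineq-BW}
\|yv\|\leq|\Lambda|\,\|y\|\,\|v\|
\end{equation}
holds for all $y\in\g$ and $v\in V$.
\end{thm}

If $\kk$ is simple and its highest root $\theta$ is normalized by $|\theta|^2=2$, the last hypothesis holds whenever $(\Lambda,\theta)\geq3$, since $|\Lambda|^2\geq(\Lambda,\theta)^2/2$. It fails for the adjoint representation, where \eqref{ineq-BW} is the theorem of Fox. We do not settle the following question, which contains Conjecture \ref{conj-LW}. Our applications use only Theorem \ref{thm-main}.

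\begin{ques}\label{ques}
Can $\frac54$ be replaced by $1$ in Theorem \ref{thm-complex}?
\end{ques}

The numbers $\|X_av\|^2$ are exactly the weights that occur in the Bochner technique. Let $(M^n,g)$ be a Riemannian manifold with curvature operator $\R$ on $\Lambda^2TM\cong\mathfrak{so}(n)$. Let $\mu_1\leq\mu_2\leq\cdots$ be its eigenvalues and $X_a$ its orthonormal eigenvectors. The curvature term in the Weitzenb\"ock formula for a tensor $v$ is
\begin{equation}\label{weights}
\sum_a\mu_a\|X_av\|^2.
\end{equation}
Gallot and Meyer \cite{GM75} and Tachibana \cite{Ta74} used that the weights are nonnegative. Petersen and Wink \cite{PW1,PW2} used in addition that each weight is at most $|\Lambda|^2\|v\|^2$ and that their sum is the Casimir constant times $\|v\|^2$. Bettiol and Goodman \cite{BG24} formulated this estimate for general representations. In this way it was shown in \cite{PW1} that, on a closed manifold,
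\begin{equation}\label{PW}
\mu_1+\cdots+\mu_{n-p}>0\quad\Longrightarrow\quad b_p=b_{n-p}=0,\qquad 1\leq p\leq n/2.
\end{equation}
That argument has to allow many weights of size $|\Lambda|^2$ at once. Theorem \ref{thm-main} shows that there is room for only one, and that the other weights are on average linear in $\Lambda$ rather than quadratic.

All manifolds below are closed and connected. For $1\leq p\leq n/2$ put $s=1+\binom p2$, $t=s+p(n-2p)$ and
$$\Sigma_p=p\,\mu_1+2(\mu_2+\cdots+\mu_s)+(\mu_{s+1}+\cdots+\mu_t).$$

\begin{thm}\label{thm-betti}
Let $(M^n,g)$ be a Riemannian manifold, $n\geq3$.
\begin{enumerate}[\rm(i)]
\item If $\Sigma_p\geq0$, then all harmonic forms of degree $p$ or $n-p$ are parallel. If moreover $\Sigma_p>0$ at some point, then $b_p=b_{n-p}=0$.
\item Let $n\geq8$. Put $c_n=2$ for even $n$ and $c_n=2-\frac2{n-1}$ for odd $n$. If
\begin{equation}\label{cond-all}
c_n\mu_1+\mu_2+\cdots+\mu_{n-1}>0,
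\end{equation}
then $b_1=\cdots=b_{n-1}=0$.
\end{enumerate}
\end{thm}

We have $\Sigma_p\geq p(\mu_1+\cdots+\mu_{n-p})$, so (i) contains \eqref{PW}. The hypothesis of \eqref{PW} allows at most $n-p-1$ negative eigenvalues, while $\Sigma_p>0$ allows $t-1$. The latter number grows like $n^2$ when $p$ is proportional to $n$. Similarly, \eqref{cond-all} is weaker than the condition $\mu_1+\cdots+\mu_{\lceil n/2\rceil}>0$ of \cite{PW1}, and it allows $n-2$ negative eigenvalues. The number of terms in \eqref{cond-all} is optimal, because $S^{n-1}\times S^1$ has $\mu_1=\cdots=\mu_{n-1}=0<\mu_n$. The gain is real also in the presence of the Bianchi identity, since every operator that is diagonal in a basis $e_i\wedge e_j$ is an algebraic curvature operator.

\begin{thm}\label{thm-einstein}
Let $(M^n,g)$ be an Einstein manifold, $n\geq5$, with
$$4\mu_1+2\mu_2+\mu_3+\cdots+\mu_{2n-6}\geq0.$$
Then $M$ is locally symmetric. If the inequality is strict at some point, then $M$ has constant sectional curvature.
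\end{thm}

In \cite{PW1} this conclusion is drawn from the stronger condition $\mu_1+\cdots+\mu_{\lfloor(n-1)/2\rfloor}\geq0$. For comparison, the Einstein product $S^2\times S^{n-2}$ has exactly $2n-4$ vanishing eigenvalues.

On a K\"ahler manifold of complex dimension $m$, the curvature operator takes values in $\mathfrak u(m)$. Its restriction to $\mathfrak u(m)$ is called the K\"ahler curvature operator.

\begin{thm}\label{thm-kahler}
Let $M$ be a K\"ahler manifold of complex dimension $m\geq2$, and let $\mu_1\leq\cdots\leq\mu_{m^2}$ be the eigenvalues of its K\"ahler curvature operator. If
\begin{equation}\label{cond-kahler}
m\mu_1+2(\mu_2+\cdots+\mu_m)>0,
\end{equation}
then $M$ has the real cohomology ring of $\mathbb{CP}^m$.
\end{thm}

Petersen and Wink \cite{PW2} proved this under the condition $\mu_1+\mu_2+(1-\frac2m)\mu_3>0$. Their condition implies \eqref{cond-kahler} and allows at most two negative eigenvalues, whereas \eqref{cond-kahler} allows $m-1$.

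Theorem \ref{thm-main} is proved by a maximum principle. We test an eigenvalue equation in $V$ against the highest weight vector that is nearest to the eigenvector. Estimating quadratic expressions in $\kk$ through highest weight vectors goes back to Lieb \cite{Li73} and Simon \cite{Si80}, who integrate over the orbit of such vectors. Majorization by highest weight vectors is the theme of Lieb and Solovej \cite{LS16}; see also Reuvers \cite{Re26}. For the symmetric powers of $\mathbb{C}^n$ as representations of $U(n)$, the theorem of \cite{LS16} on cloning channels gives a positive answer to Question \ref{ques}.

Section \ref{sect-pre} collects the notation and some facts on majorization. Theorems \ref{thm-main} and \ref{thm-complex} are proved in Section \ref{sect-proof}, and their sharpness is discussed in Section \ref{sect-sharp}. Section \ref{sect-geom} contains the proofs of Theorems \ref{thm-betti}--\ref{thm-kahler} and a pinching theorem in the Frobenius norm.

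\section{Preliminaries}\label{sect-pre}
Hermitian inner products are linear in the first variable. For a Hermitian operator or form $A$, let $\sigma_k(A)$ be the sum of its $k$ largest eigenvalues. If $k$ exceeds the dimension, we put $\sigma_k(A)=\Tr A$. A list of real numbers is \emph{weakly majorized} by another if, for each $k$, the sum of its $k$ largest members is at most the corresponding sum for the other list. It is \emph{majorized} if the total sums also agree.

Ky Fan's principle \cite{Bh97} says that $\sigma_k(A)$ is the maximum of $\sum_{a=1}^k\ip{Ay_a}{y_a}$ over orthonormal $y_1,\cdots,y_k$. Hence $\sigma_k$ is subadditive. The next two lemmas are standard.

\begin{lem}\label{lem-block}
Let $A$ be a positive semi-definite operator on an orthogonal sum of two spaces, with diagonal blocks $A_1$ and $A_2$. Then $\sigma_k(A)\leq\sigma_k(A_1)+\sigma_k(A_2)$ for all $k$.
\end{lem}
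\begin{proof}
Let $P_1,P_2$ be the two orthogonal projections. Then
$$A=A^{1/2}P_1A^{1/2}+A^{1/2}P_2A^{1/2},$$
and the $i$-th summand has the same nonzero eigenvalues as $P_iAP_i$. Now use subadditivity.
\end{proof}

\begin{lem}\label{lem-abel}
Let $x,y\in\mathbb{R}^N$ satisfy $x_1+\cdots+x_k\leq y_1+\cdots+y_k$ for all $k$, with equality for $k=N$. If $\mu_1\leq\cdots\leq\mu_N$, then $\sum_ax_a\mu_a\geq\sum_ay_a\mu_a$.
\end{lem}
\begin{proof}
Summation by parts gives
$$\sum_a(x_a-y_a)\mu_a=\sum_{k<N}(\mu_{k+1}-\mu_k)\sum_{a\leq k}(y_a-x_a)\geq0.\qedhere$$
\end{proof}

Extend the inner product of $\kk$ to a Hermitian inner product on $\g$. Let $y\mapsto y^*$ be the conjugate-linear map with $X^*=-X$ for $X\in\kk$. It is an isometry, and $\ip{yu}{v}=\ip{u}{y^*v}$ for $u,v\in V$. A maximal torus and a choice of positive roots give an orthogonal decomposition
\begin{equation}\label{triang}
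\g=\hh\oplus\nn^-\oplus\nn^+,\qquad(\nn^-)^*=\nn^+.
\end{equation}
We identify weights with elements of $\hh$ fixed by $*$, so that $h\in\hh$ acts on a vector of weight $\Lambda$ by the scalar $\ip h\Lambda$. For a positive root $\alpha$, choose a unit root vector $e_\alpha\in\nn^+$ and put $f_\alpha=e_\alpha^*$. Then $[e_\alpha,f_\alpha]=\alpha$. Each $y\in\g$ can be written uniquely as
\begin{equation}\label{decomp}
y=h+f+(f')^*,\qquad h\in\hh,\quad f,f'\in\nn^-.
\end{equation}
Here $h$ and $f$ depend linearly on $y$, and $f'$ depends conjugate-linearly on $y$. If $y\in\kk$, then $f'=-f$.

\begin{prop}\label{prop-z}
Let $z\in V$ be a unit highest weight vector. Then
\begin{equation}\label{yz}
\|yz\|^2=|\ip h\Lambda|^2+\|fz\|^2,\qquad\Big\|\sum_\alpha c_\alpha f_\alpha z\Big\|^2=\sum_\alpha(\Lambda,\alpha)|c_\alpha|^2.
\end{equation}
Hence $T_z$ has the spectrum $\omega(\Lambda)$. Moreover $\Tr S_v=\omega_1+\cdots+\omega_N$ for every unit vector $v$.
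\end{prop}
\begin{proof}
We have $yz=\ip h\Lambda z+fz$. The vectors $z$ and $f_\alpha z$ have distinct weights, so they are orthogonal, and $\|f_\alpha z\|^2=\ip{[e_\alpha,f_\alpha]z}{z}=(\Lambda,\alpha)$. This proves \eqref{yz}. For an orthonormal basis $X_a$ of $\kk$, the Casimir operator $\sum_aX_a^*X_a$ is a scalar on $V$. Therefore $\Tr S_v=\sum_a\|X_av\|^2$ does not depend on the unit vector $v$, and it equals $\Tr T_z$.
\end{proof}

\section{Proof of the majorization theorems}\label{sect-proof}
Let $u\in V$ be nonzero. The $K$-orbit of a highest weight vector spans $V$, so the function $g\mapsto|\ip{gz}{u}|$ has a positive maximum on $K$, say at $g_0$. The vector $g_0z$ is a highest weight vector for the conjugate of \eqref{triang} by $g_0$, and this conjugation does not change the numbers \eqref{omega}. After replacing \eqref{triang} by its conjugate and multiplying $u$ by a scalar, we may thus assume that
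\begin{equation}\label{nearest}
\ip zu=1,\qquad|\ip{gz}{u}|\leq1\quad\text{for all }g\in K.
\end{equation}
Define a complex bilinear form on $\nn^-$ by
$$\beta(f',f)=\ip{f'fz}{u}.$$

\begin{lem}\label{lem-key}
Assume \eqref{nearest}. Then:
\begin{enumerate}[\rm(i)]
\item $\ip{fz}{u}=0$ for all $f\in\nn^-$, and $\beta$ is symmetric;
\item for $y$ as in \eqref{decomp},
$$\ip{y^*yz}{u}=|\ip h\Lambda|^2+\|fz\|^2+\beta(f',f);$$
\item $|\beta(f',f)|\leq\|f'z\|\,\|fz\|$ for all $f,f'\in\nn^-$.
\end{enumerate}
\end{lem}
\begin{proof}
For $f\in\nn^-$ put $X=f-f^*\in\kk$ and $\varphi(\tau)=\Ree\ip{\exp(\tau X)z}{u}$. By \eqref{nearest}, $\varphi$ has a maximum at $\tau=0$.

(i) We have $0=\varphi'(0)=\Ree\ip{fz}{u}$. Replacing $f$ by $\sqrt{-1}f$ gives $\ip{fz}{u}=0$. Since $[f',f]\in\nn^-$, it follows that $\beta$ is symmetric.

(ii) The space $\g z$ is contained in $\mathbb{C}z\oplus\nn^-z$. By (i) and $\ip zu=1=\ip zz$,
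\begin{equation}\label{tangent}
\ip wu=\ip wz\qquad\text{for all }w\in\mathbb{C}z\oplus\nn^-z.
\end{equation}
Using $y^*=h^*+f^*+f'$ and $f^*z=0$, we get $y^*yz=f'fz+w$, where
$$w=\ip h\Lambda\,y^*z+h^*fz+[f^*,f]z\in\mathbb{C}z\oplus\nn^-z.$$
The vector $f'fz$ is a sum of vectors of weights lower than $\Lambda$, so it is orthogonal to $z$. Thus \eqref{tangent} gives
$$\ip wu=\ip wz=\ip{y^*yz}{z}=\|yz\|^2,$$
and (ii) follows from \eqref{yz}.

(iii) Apply (ii) to $y=X$, for which $h=0$ and $f'=-f$. This gives
$$0\geq\varphi''(0)=-\Ree\ip{X^*Xz}{u}=\Ree\beta(f,f)-\|fz\|^2.$$
Multiplying $f$ by complex numbers of modulus one, we obtain $|\beta(f,f)|\leq\|fz\|^2$. Since $\beta$ is symmetric,
$$4|\beta(f',f)|=|\beta(f+f',f+f')-\beta(f-f',f-f')|\leq2\|fz\|^2+2\|f'z\|^2.$$
Replace $(f',f)$ by $(\tau^{-1}f',\tau f)$ and take the infimum over $\tau>0$.
\end{proof}

For $a,b\geq0$, consider the Hermitian form on $\g$ given by
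$$M_{a,b}(y)=|\ip h\Lambda|^2+a\|fz\|^2+b\|f'z\|^2+\Ree\beta(f',f).$$
It is Hermitian because $\beta(f',f)$ is sesquilinear in $y$.

\begin{lem}\label{lem-M}
If $4ab\geq1$, then the eigenvalues of $M_{a,b}$ are weakly majorized by the numbers $|\Lambda|^2$ and $(a+b)(\Lambda,\alpha)$, $\alpha>0$, completed by zeros.
\end{lem}
\begin{proof}
The form is the direct sum of a form on $\hh$, with eigenvalues $|\Lambda|^2,0,\cdots,0$, and a form $M'$ on $\nn^-\oplus\nn^+$. By Lemma \ref{lem-key}(iii) and $4ab\geq1$, the form $M'$ is positive semi-definite. By \eqref{yz}, its two diagonal blocks have the eigenvalues $a(\Lambda,\alpha)$ and $b(\Lambda,\alpha)$. Lemma \ref{lem-block} shows that $\sigma_k(M')$ is at most the sum of the $k$ largest numbers $(a+b)(\Lambda,\alpha)$. Finally,
$$\sigma_k(M_{a,b})=\max\{\sigma_k(M'),\ |\Lambda|^2+\sigma_{k-1}(M')\},$$
which proves the lemma.
\end{proof}

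\begin{proof}[Proof of Theorems \ref{thm-main} and \ref{thm-complex}]
Let $y_1,\cdots,y_k\in\g$ be orthonormal, and consider the Hermitian operator $L=\sum_jy_j^*y_j$ on $V$. Let $\ell$ be its largest eigenvalue and $u$ a corresponding eigenvector. For every unit vector $v$,
$$\sum_{j=1}^k\|y_jv\|^2=\ip{Lv}{v}\leq\ell.$$
Arrange \eqref{nearest} for this $u$. Then $\ell=\ip{z}{Lu}=\ip{Lz}{u}$. Taking real parts in Lemma \ref{lem-key}(ii), we find
\begin{equation}\label{ell}
\ell=\sum_{j=1}^kM_{1,0}(y_j).
\end{equation}

Suppose that all $y_j$ lie in $\kk$. On $\kk$ we have $f'=-f$, so $M_{1,0}=M_{\frac12,\frac12}$ there. By Ky Fan's principle and Lemma \ref{lem-M},
$$\ell\leq\sigma_k(M_{\frac12,\frac12})\leq\omega_1+\cdots+\omega_k.$$
Together with Proposition \ref{prop-z}, this proves Theorem \ref{thm-main}.

In general $M_{1,0}\leq M_{1,\frac14}$, so $\ell\leq\sigma_k(M_{1,\frac14})$. Lemma \ref{lem-M} now gives the majorization in Theorem \ref{thm-complex}. The case $k=1$ is \eqref{ineq-BW}, and equality holds there for $y=\Lambda$ and $v=z$.
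\end{proof}

\section{Sharpness of the estimates}\label{sect-sharp}
On $\mathfrak{so}(n)=\Lambda^2\mathbb{R}^n$ we always use the inner product for which the $e_i\wedge e_j$, $i<j$, are orthonormal. The standard weights $\varepsilon_1,\cdots,\varepsilon_{\lfloor n/2\rfloor}$ are then orthonormal. The positive roots are $\varepsilon_i\pm\varepsilon_j$ for $i<j$, together with the $\varepsilon_i$ when $n$ is odd.

\begin{prop}\label{prop-sharp}
\begin{enumerate}[\rm(i)]
\item Let $V$ be the space of harmonic polynomials of degree $d\geq1$ on $\mathbb{R}^n$, $n\geq3$, with $K=SO(n)$. Then equality is attained in \eqref{ineq-main} for every $k$.
\item Let $K$ and $\Lambda\neq0$ be arbitrary. Let $\alpha_1,\cdots,\alpha_{k-1}$ be positive roots for which $w_j=(\Lambda,\alpha_j)$ are the $k-1$ largest of the numbers $(\Lambda,\alpha)$, and assume that all $w_j>0$. In the representation of highest weight $m\Lambda$, the maximum of the left-hand side of \eqref{ineq-main} is
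$$m^2|\Lambda|^2+m(w_1+\cdots+w_{k-1})+o(m),\qquad m\to\infty.$$
\end{enumerate}
\end{prop}
\begin{proof}
(i) Here $\Lambda=d\varepsilon_1$, and the nonzero entries of $\omega(\Lambda)$ are $d^2$ and $n-2$ copies of $d$. It suffices to treat $k\leq n-1$. Let $v$ be a unit harmonic polynomial of degree $d$ that depends only on $x_1,\cdots,x_{k+1}$ and is invariant under rotations of $x_2,\cdots,x_{k+1}$. Put $X_a=e_1\wedge e_{a+1}$ for $a\leq k$. Then $\sum_a\|X_av\|^2$ is the eigenvalue of the Casimir operator of $\mathfrak{so}(k+1)$ on $v$, which is $d(d+k-1)=d^2+(k-1)d$.

(ii) The upper bound for large $m$ is Theorem \ref{thm-main}. For the lower bound we use the oscillator approximation of Holstein and Primakoff \cite{HP40}. Put $H_0=\Lambda/|\Lambda|$ and $H_j=(e_{\alpha_j}+f_{\alpha_j})/\sqrt2$. The elements $\sqrt{-1}H_j$, $0\leq j<k$, are orthonormal in $\kk$. Put $A_j=e_{\alpha_j}/\sqrt{mw_j}$.

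Fix $D$, and consider the span of the weight vectors whose weight differs from $m\Lambda$ by a sum of at most $D$ simple roots. This space is annihilated by each $e_\alpha^{D+1}$, and its weights are $O(m)$. By the representation theory of $\mathfrak{sl}_2$, every root vector has norm $O(\sqrt m)$ on it. Hence, on this space,
$$[A_i,A_j^*]=\delta_{ij}+O(m^{-1/2}),\qquad[A_i^*,A_j^*]=O(m^{-1/2}).$$
Since also $A_jz=0$, the inner products of fixed words in the $A_j,A_j^*$ applied to $z$ converge to those of $k-1$ independent harmonic oscillators. On the monomial $\prod_j(A_j^*)^{n_j}z$, the operator $H_0^2$ acts by $m^2|\Lambda|^2-2m\sum_jn_jw_j+O(1)$.

Let $A$ be the annihilation operator of one oscillator, with vacuum $\psi_0$. Fix a polynomial $F$ such that $\psi=F(A^*)\psi_0$ is a unit vector, and let $v$ be the normalization of $F(A_1^*)\cdots F(A_{k-1}^*)z$. Then
$$\sum_{j=0}^{k-1}\|H_jv\|^2=m^2|\Lambda|^2+m\Big(\sum_jw_j\Big)\ip{\big(\tfrac12(A+A^*)^2-2A^*A\big)\psi}{\psi}+o(m).$$
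The operator in parentheses is $1-P^2$, where $P=\sqrt{-1}(A^*-A)/\sqrt2$ is the momentum operator. The vectors $F(A^*)\psi_0$ form a core for $P$, and $0$ lies in the spectrum of $P$. So $\|P\psi\|$ can be made arbitrarily small, which proves (ii).
\end{proof}

\section{Applications to curvature operators}\label{sect-geom}
For a symmetric operator $\R$ on $\kk$ and an orthonormal basis $X_a$ of $\kk$, the Weitzenb\"ock operator on a representation of $K$ is
$$q(\R)=-\sum_a(\R X_a)\,X_a.$$
It does not depend on the basis, and it preserves every subrepresentation.

\begin{thm}\label{thm-weitz}
If $\R$ has the eigenvalues $\mu_1\leq\cdots\leq\mu_N$, then on the irreducible representation with highest weight $\Lambda$,
$$q(\R)\geq\omega_1\mu_1+\omega_2\mu_2+\cdots+\omega_N\mu_N.$$
\end{thm}
\begin{proof}
Choose the $X_a$ to be eigenvectors of $\R$. Then $\ip{q(\R)v}{v}$ is the sum \eqref{weights}. Apply Theorem \ref{thm-main} and Lemma \ref{lem-abel} with $x_a=\|X_av\|^2$ and $y=\omega(\Lambda)$.
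\end{proof}

We normalize the curvature operator so that the unit sphere has $\R=\Id$. We use two classical Weitzenb\"ock formulas; see \cite[Chapter 9]{Pe16} and \cite{PW1}. A harmonic form $\phi$ satisfies
\begin{equation}\label{W1}
\nabla^*\nabla\phi+q(\R)\phi=0,
\end{equation}
and the curvature tensor $\mathrm{Rm}$ of an Einstein metric satisfies
\begin{equation}\label{W2}
\nabla^*\nabla\mathrm{Rm}+\tfrac12\,q(\R)\mathrm{Rm}=0.
\end{equation}
On $1$-forms, $q(\R)$ is the Ricci tensor.

\begin{proof}[Proof of Theorem \ref{thm-betti}]
(i) The representations $\Lambda^p\mathbb{C}^n$ and $\Lambda^{n-p}\mathbb{C}^n$ of $SO(n)$ are equivalent. For $p<n/2$ they are irreducible with highest weight $\varepsilon_1+\cdots+\varepsilon_p$. For $p=n/2$ there are two summands, with highest weights $\varepsilon_1+\cdots+\varepsilon_{p-1}\pm\varepsilon_p$. In each case $|\Lambda|^2=p$. The number $(\Lambda,\alpha)$ equals $2$ for $\binom p2$ positive roots, $1$ for $p(n-2p)$ positive roots, and $0$ for the others. So the nonzero entries of $\omega(\Lambda)$ are
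\begin{equation}\label{omega-p}
p,\quad 2\ \ \big(\tbinom p2\text{ times}\big),\quad 1\ \ \big(p(n-2p)\text{ times}\big),
\end{equation}
and their sum is $p(n-p)$. Theorem \ref{thm-weitz} gives $q(\R)\geq\Sigma_p$. For a harmonic form $\phi$ of degree $p$ or $n-p$, \eqref{W1} yields
$$0\geq\int_M|\nabla\phi|^2+\Sigma_p|\phi|^2.$$
If $\Sigma_p\geq0$, then $\phi$ is parallel and vanishes wherever $\Sigma_p>0$. Now apply the Hodge theorem.

(ii) Put $l=\lceil n/2\rceil$, so that $c_n=(n-2)/(l-1)$. Let $y$ be the vector of coefficients of \eqref{cond-all}, divided by their sum. Then
$$y_1=\frac1l\geq\frac2{n+1},\qquad y_2=\cdots=y_{n-1}=\frac{l-1}{l(n-2)}\geq\frac1n.$$
Let $x$ be the vector \eqref{omega-p} divided by $p(n-p)$, and complete $x$ and $y$ by zeros. By Lemma \ref{lem-abel} and (i), it suffices to show that $x_1+\cdots+x_k\leq y_1+\cdots+y_k$ for $k\leq n-1$. We always have $x_1=1/(n-p)\leq y_1$. There are four cases.
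\begin{itemize}
\item If $p=1$, then $x_1=\cdots=x_{n-1}$, while $y_1\geq\cdots\geq y_{n-1}$ have the same sum.
\item If $p=2$, then $x_1+x_2=\frac2{n-2}\leq\frac2{n+1}+\frac1n$ because $n\geq8$, and $x_a\leq\frac1{2n-4}\leq\frac1n$ for $a\geq3$.
\item If $p\geq3$ and $(n,p)\neq(8,3)$, then $p(n-p)\geq2n$, so $x_a\leq\frac1n$ for $a\geq2$.
\item If $(n,p)=(8,3)$, the first partial sums of $x$ are $\frac3{15},\frac5{15},\frac7{15},\frac9{15}$ and those of $y$ are $\frac28,\frac38,\frac48,\frac58$. Moreover $x_a\leq\frac1{15}$ for $a\geq5$.
\end{itemize}
The required inequalities hold in every case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-einstein}]
For an Einstein metric, $\mathrm{Rm}$ is the sum of the Weyl tensor $W$ and a parallel $SO(n)$-invariant tensor, which is annihilated by $q(\R)$. Hence $W$ satisfies \eqref{W2}. For $n\geq5$, the complexified Weyl tensors form the irreducible representation with $\Lambda=2\varepsilon_1+2\varepsilon_2$. Here $|\Lambda|^2=8$. The number $(\Lambda,\alpha)$ equals $4$ for one positive root, $2$ for $2(n-4)$ positive roots, and $0$ for the others. By Theorem \ref{thm-weitz},
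$$0\geq\int_M|\nabla W|^2+(4\mu_1+2\mu_2+\mu_3+\cdots+\mu_{2n-6})|W|^2.$$
Thus $W$, and hence $\mathrm{Rm}$, is parallel. If the hypothesis is strict at some point, then $W$ vanishes there and so everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-kahler}]
Since $\R$ vanishes on the orthogonal complement of $\mathfrak u(m)\subset\mathf{so}(2m)$, we may compute $q(\R)$ with $K=U(m)$. The weights $\varepsilon_i$ are orthonormal, and the positive roots are $\varepsilon_i-\varepsilon_j$, $i<j$. Let $1\leq d=p+q\leq m$. The primitive $(p,q)$-forms are an irreducible representation whose highest weight has $p$ entries of one sign and $q$ entries of the other, all of modulus $1$, and $m-d$ zero entries. So the nonzero entries of $\omega(\Lambda)$ are
$$d,\quad 2\ \ (pq\text{ times}),\quad 1\ \ \big(d(m-d)\text{ times}\big),$$
with sum $c=d(m+1-d)+2pq$. Let $x=\omega(\Lambda)/c$. We claim that
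\begin{equation}\label{kahler-sums}
x_1+\cdots+x_k\leq\frac{m+2(k-1)}{3m-2},\qquad1\leq k\leq m,
\end{equation}
if $d=1$ or $pq\neq0$.
\begin{itemize}
\item If $d=1$, the left-hand side is $k/m$, and \eqref{kahler-sums} reads $(m-k)(m-2)\geq0$.
\item If $p=q=1$, then $x_1=x_2=\frac1m$ and $x_a\leq\frac1{2m}\leq\frac2{3m-2}$ for $a\geq3$. The cases $k=1,2$ read $(m-1)(m-2)\geq0$ and $(m-2)^2\geq0$, and the others follow.
\item If $d\geq3$ and $pq\neq0$, then $pq\geq d-1$, so $c\geq3m-2+(d-3)(m-d)\geq3m-2$. The sum of the first $k$ entries of $\omega(\Lambda)$ is at most $m+2(k-1)$.
\end{itemize}
This proves the claim. The right-hand sides of \eqref{kahler-sums} are the partial sums of the normalized coefficients of \eqref{cond-kahler}. By Lemma \ref{lem-abel} and Theorem \ref{thm-weitz}, $q(\R)$ is therefore positive definite on these representations.

The case $d=1$ shows that the Ricci curvature is positive. By Bochner's theorem there are then no nonzero harmonic forms of type $(p,0)$ or $(0,p)$ with $p\geq1$. By \eqref{W1}, there are no nonzero primitive harmonic $(p,q)$-forms with $pq\neq0$. So the constants are the only primitive harmonic forms, and the Lefschetz decomposition shows that the powers of the K\"ahler class form a basis of $H^*(M;\mathbb{R})$.
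\end{proof}

Majorization controls every convex function of the weights. Applied to the square, it gives a pinching theorem in the Frobenius norm $\|\cdot\|$ of operators on $\Lambda^2TM$.

\begin{cor}\label{cor-pinch}
Let $(M^n,g)$ be a Riemannian manifold, $n\geq3$, and let $\bar\mu=\mathrm{scal}/(n(n-1))$ be the mean eigenvalue of $\R$. If $1\leq p\leq n/2$ and
$$\|\R-\bar\mu\Id\|<\bar\mu\,(n-p)\sqrt{\frac p{n+p-2}}$$
at every point, then $b_p=b_{n-p}=0$.
\end{cor}
\begin{proof}
The numbers \eqref{omega-p} have sum $p(n-p)$, and the sum of their squares is $p(n+p-2)$. By the Cauchy--Schwarz inequality,
$$\Sigma_p=\bar\mu\,p(n-p)+\sum_a\omega_a(\mu_a-\bar\mu)\geq\bar\mu\,p(n-p)-\sqrt{p(n+p-2)}\,\|\R-\bar\mu\Id\|>0.$$
Now apply Theorem \ref{thm-betti}(i).
\end{proof}

\begin{rem}
The threshold in Corollary \ref{cor-pinch} is at least $\bar\mu\sqrt{p(n-p)/3}$. For $n\geq4$, the product of unit spheres $S^p\times S^{n-p}$ satisfies $\|\R-\bar\mu\Id\|\leq\bar\mu\sqrt{3p(n-p)}$. So the threshold is optimal up to a factor $3$, uniformly in $n$ and $p$. If only the bound $p$ on each single weight is used, the same argument gives the threshold $\bar\mu\sqrt{n-p}$.
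\end{rem}

\begin{thebibliography}{99}

\bibitem{BG24} R. G. Bettiol and M. J. Goodman, \emph{Curvature operators and rational cobordism}, Adv. Math. \textbf{458} (2024), 109995.

\bibitem{Bh97} R. Bhatia, \emph{Matrix Analysis}, Graduate Texts in Mathematics 169, Springer, New York, 1997.

\bibitem{BW05} A. B\"ottcher and D. Wenzel, \emph{How big can the commutator of two matrices be and how big is it typically?}, Linear Algebra Appl. \textbf{403} (2005), 216--228.

\bibitem{BW08} A. B\"ottcher and D. Wenzel, \emph{The Frobenius norm and the commutator}, Linear Algebra Appl. \textbf{429} (2008), 1864--1885.

\bibitem{Fox} D. J. F. Fox, \emph{Sharp commutator bounds on complex simple Lie algebras: the B\"ottcher--Wenzel inequality and the comass of the Cartan $3$-form}, arXiv:2610.11800.

\bibitem{GM75} S. Gallot and D. Meyer, \emph{Op\'erateur de courbure et laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne}, J. Math. Pures Appl. \textbf{54} (1975), 259--284.

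\bibitem{GLLZ} J. Q. Ge, F. G. Li, Z. Q. Lu and Y. Zhou, \emph{On some conjectures by Lu and Wenzel}, Linear Algebra Appl. \textbf{592} (2020), 134--164.

\bibitem{GT08} J. Q. Ge and Z. Z. Tang, \emph{A proof of the DDVV conjecture and its equality case}, Pacific J. Math. \textbf{237} (2008), 87--95.

\bibitem{HP40} T. Holstein and H. Primakoff, \emph{Field dependence of the intrinsic domain magnetization of a ferromagnet}, Phys. Rev. \textbf{58} (1940), 1098--1113.

\bibitem{Li73} E. H. Lieb, \emph{The classical limit of quantum spin systems}, Comm. Math. Phys. \textbf{31} (1973), 327--340.

\bibitem{LS16} E. H. Lieb and J. P. Solovej, \emph{Proof of the Wehrl-type entropy conjecture for symmetric $SU(N)$ coherent states}, Comm. Math. Phys. \textbf{348} (2016), 567--578.

\bibitem{Lu11} Z. Q. Lu, \emph{Normal scalar curvature conjecture and its applications}, J. Funct. Anal. \textbf{261} (2011), 1284--1308.

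\bibitem{LW17} Z. Q. Lu and D. Wenzel, \emph{Commutator estimates comprising the Frobenius norm -- looking back and forth}, in: Large Truncated Toeplitz Matrices, Toeplitz Operators, and Related Topics, Oper. Theory Adv. Appl. 259, Birkh\"auser, 2017, 533--559.

\bibitem{Pe16} P. Petersen, \emph{Riemannian Geometry}, 3rd ed., Graduate Texts in Mathematics 171, Springer, 2016.

\bibitem{PW1} P. Petersen and M. Wink, \emph{New curvature conditions for the Bochner technique}, Invent. Math. \textbf{224} (2021), 33--54.

\bibitem{PW2} P. Petersen and M. Wink, \emph{Vanishing and estimation results for Hodge numbers}, J. Reine Angew. Math. \textbf{780} (2021), 197--219.

\bibitem{Re26} R. Reuvers, \emph{Minimal output entropy for the channels that add or remove a box of a Young diagram, and a Pauli principle for every permutation symmetry}, arXiv:2609.33498.

\bibitem{Si80} B. Simon, \emph{The classical limit of quantum partition functions}, Comm. Math. Phys. \textbf{71} (1980), 247--276.

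\bibitem{Ta74} S. Tachibana, \emph{A theorem on Riemannian manifolds of positive curvature operator}, Proc. Japan Acad. \textbf{50} (1974), 301--302.

\bibitem{VJ08} S.-W. Vong and X.-Q. Jin, \emph{Proof of B\"ottcher and Wenzel's conjecture}, Oper. Matrices \textbf{2} (2008), 435--442.

\end{thebibliography}

\end{document}
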